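\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\bC}{\mathbf C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Singular hypersurfaces and phase transitions]{Singular minimal and
constant mean curvature hypersurfaces as limits of phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

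Let $(M,g)$ be a compact connected Riemannian manifold of dimension
$n+1\geq 2$, whose boundary is smooth or empty. Let $W$ be a smooth function
on $\R$ which vanishes at $\pm1$, is positive elsewhere and satisfies
$W''(\pm1)>0$. For $\e>0$ we set
\[
E_\e(u):=\int_M\big(\e^2|\nabla u|^2+W(u)\big),\qquad V(u):=\int_M u,\qquad
c_\star:=\int_{-1}^1\sqrt{W}.
\]
The critical points of $E_\e$ on a level set of $V$ solve
\begin{equation}\label{eq:AC}
-\e^2\Delta_g u+\tfrac12W'(u)=\e\lambda
\end{equation}
with zero Neumann data, for some constant $\lambda$. The free critical points
solve the same problem with $\lambda=0$, which is the Allen-Cahn equation.

As $\e\to0$, the functionals $E_\e/(2c_\star\e)$ converge to the perimeter in
the sense of $\Gamma$-convergence \cite{Mod}. In a closed manifold of dimension
at least $3$, solutions of the Allen-Cahn equation with the usual potential,
energy $O(\e)$ and bounded Morse index concentrate on minimal hypersurfaces
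which are smooth outside a set of dimension at most $n-7$ \cite{HT,TW,Gua}. From
dimension $8$ on, the natural class of interfaces therefore contains singular
hypersurfaces. This paper is about which of them do occur.

\section{Statement of the problem}

For smooth hypersurfaces, F.~Pacard and M.~Ritor\'e \cite{PR} proved that a
nondegenerate minimal hypersurface which separates $M$ is the limit interface
of a family of critical points of $E_\e$. They obtained the same conclusion,
under a volume constraint, for volume-nondegenerate constant mean curvature
hypersurfaces. For minimal hypersurfaces of closed manifolds, R.~Caju and
P.~Gaspar \cite{CG} allowed Jacobi fields which come from isometries,
G.~De~Philippis and A.~Pigati \cite{DP} found a variational proof, and the
Morse index of the solutions is known from \cite{CM,CG}. Solutions with several
layers are built in \cite{PKWY}. J.~Chen and P.~Gaspar \cite{ChG} showed that a
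degenerate minimal hypersurface need not be a limit interface.

In all these works the hypersurface is smooth. The singular case is one of the
open problems listed in \cite[\S5]{PR}. We split it into two questions.

\begin{itemize}
\item[(P-1)] {\em Is a nondegenerate separating minimal hypersurface with
singularities the limit interface of critical points of $E_\e$?}
\item[(P-2)] {\em Is a volume-nondegenerate separating constant mean curvature
hypersurface with singularities the limit interface of critical points of
$E_\e$ with prescribed volume?}
\end{itemize}

For isolated local minimizers of the perimeter the answer is positive, by
R.~Kohn and P.~Sternberg \cite{KS}. Stable examples with isolated singularities
are provided by N.~Smale \cite{Sm} and Z.~Wang \cite{Wa}. In $\R^{n+1}$,
F.~Pacard and J.~Wei \cite{PW} constructed solutions near smooth hypersurfaces
which are asymptotic to a cone. We know of no general result for unstable
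singular hypersurfaces. The construction of \cite{PR} needs Fermi coordinates,
and the argument of \cite{DP} needs the hypersurface to be isolated among
stationary varifolds.

We answer both questions positively when the singularities are strictly
minimizing. The index is arbitrary and the singular set may be fractal. We also
show that, with no assumption on the singularities, the answer to (P-1) is
negative, even for a strictly stable hypersurface with two conical points.

\section{Definitions and preliminaries}

\subsection{Admissible hypersurfaces}

\begin{definition}
Assume that $M$ is the disjoint union of two nonempty open sets $M^\pm$ and of
their common topological boundary. Let $N$ be the set of points near which this
boundary is a smooth embedded hypersurface, meeting $\del M$ orthogonally along
$\del N=N\cap\del M$. We call $N$ {\em admissible} if it is dense in this
boundary, its area $|N|$ is finite, and the singular set
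$S:=\overline N\setminus N$ satisfies $\mathcal H^n(S)=0$.
\end{definition}

Let $\nu$ be the unit normal pointing into $M^+$. We always assume that
$h:=\dv_N\nu$ is constant. We write $d_N$ and $d_S$ for the distances to
$\overline N$ and to $S$, with $d_S\equiv1$ if $S$ is empty. Let $P$ denote
the perimeter relative to the interior of $M$, so that $P(M^-)=|N|$. For a set
$F$ of finite perimeter we put
\[
\cA(F):=P(F)-|N|-h\,(|F|-|M^-|),\qquad
\cD(F):=\int_{F\triangle M^-}\frac{d_N}{d_S^2}.
\]
Near any compact subset of $N$, we can extend $\nu$ to a unit vector field $Y$
tangent to $\del M$. Its flow defines coordinates $(y,t)$, $y\in N$, in which
$Y=\del_t$.

\subsection{The Jacobi operator}

The support of a function of $C^\infty_c(N)$ avoids $S$ but may meet $\del N$.
On such functions the second variation of $\cA$ is
\[
Q(\phi):=\int_N\Big(|\nabla\phi|^2-\big(|A_N|^2+\mathrm{Ric}(\nu,\nu)\big)
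\phi^2\Big)-\int_{\del N}A_{\del M}(\nu,\nu)\,\phi^2,
\]
where $A_{\del M}=\nabla\nu_{\del M}$ and $\nu_{\del M}$ is the outer normal.
The associated operators are $\cL:=\Delta_N+|A_N|^2+\mathrm{Ric}(\nu,\nu)$ and
$\mathcal B:=\del_{\nu_{\del M}}-A_{\del M}(\nu,\nu)$.

If $t$ is the signed distance to a smooth hypersurface, we define functions
$H_j$ on the hypersurface by
\[
\Delta_g t=H_0+H_1t+\tfrac12H_2t^2+O(t^3).
\]
Thus $H_0$ is the sum of the principal curvatures and
$H_1=-|A|^2-\mathrm{Ric}(\nu,\nu)$. By the Riccati equation, $H_2$ is a cubic
polynomial in $A$ whose coefficients are smooth functions of the unit normal.
Let $\chi$ have compact support in the hypersurface and let $j\in\{1,2,3\}$. A
direct computation shows that
\begin{equation}\label{eq:conf}
\text{replacing $g$ by $e^{2\chi t^j}g$ near the hypersurface adds
$n\,j!\,\chi$ to $H_{j-1}$.}
\end{equation}
The induced metric and the functions $H_i$ with $i<j-1$ do not change.

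\subsection{Nondegeneracy}

\begin{definition}
A {\em Jacobi field} is a function $v\in C^\infty(N)$ such that
\[
\cL v=0\ \text{ in }N,\qquad \mathcal Bv=0\ \text{ on }\del N,\qquad
\int_Nv^2d_S^{-2}<\infty .
\]
A minimal $N$ is {\em nondegenerate} if all its Jacobi fields vanish. It is
{\em nondegenerate up to isometries} if each of them is the normal component of
a Killing field of $M$ tangent to $\del M$. The {\em index} of $N$ is the
supremum of the dimensions of the subspaces of $C_c^\infty(N)$ on which $Q$ is
negative definite.

{\em Volume-nondegeneracy} (up to isometries) is defined in the same way,
$\cL v=0$ being replaced by the conditions that $\cL v$ is constant and
$\int_Nv=0$. The {\em volume-index} is computed on functions of mean zero.
\end{definition}

When $S$ is empty, nondegeneracy and volume-nondegeneracy have the same meaning
as in \cite{PR}.

\subsection{Strictly minimizing singularities}

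\begin{definition}\label{de:SM}
$N$ has {\em strictly minimizing singularities} if there are an open set
$U\supset S$ and a constant $c_0>0$ such that
\begin{equation}\label{eq:SM}
\cA(F)\geq c_0\,\cD(F)\qquad\text{whenever } F\triangle M^-\subset U .
\end{equation}
\end{definition}

This condition only involves an arbitrarily small neighborhood of $S$, and it
is void when $N$ is smooth. We shall verify it by looking at blow-ups.

Call $\bC\subset\R^{d+1}$ a {\em strict cone} if it is a nonflat minimal
hypercone, smooth away from $0$, which is strictly stable and strictly
minimizing in the sense of R.~Hardt and L.~Simon. We only use the following
properties, for which we refer to \cite[Theorems 2.1 and 3.2]{HS} and
\cite[\S2]{ES}. With $r=|x|$, there are a positive function $\varphi_1$ on the
link and an exponent $\gamma\in(\frac{2-d}2,0)$ such that
$\cL(r^\gamma\varphi_1)=0$. The two sides of $\bC$ contain smooth minimal
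hypersurfaces $\Gamma_{\pm1}$, each of which meets every ray of its side once
and transversally. Outside a compact set, $\Gamma_{\pm1}$ is the normal graph
over $\bC$ of
\begin{equation}\label{eq:HS}
\pm r^\gamma\varphi_1+v_\pm,\qquad |\nabla^jv_\pm|\leq C_j\,
r^{\gamma-\alpha_0-j}\quad(j\geq0),
\end{equation}
for some $\alpha_0>0$. The {\em leaves} of $\bC$ are $\Gamma_0:=\bC$ and
$\Gamma_{\pm\tau}:=\tau^{1/(1-\gamma)}\Gamma_{\pm1}$ for $\tau>0$.

\begin{definition}\label{de:mod}
$N$ is {\em modelled on} a finite family of strict cones if
$S\cap\del M=\emptyset$ and the following holds whenever $d_S(x_j)\to0$ and
$s_j\to0$. Along a subsequence, the dilations of $\overline N$ about $x_j$ by
the factors $1/s_j$ converge locally to the empty set, to a hyperplane, or to a
set congruent to $\Gamma_\tau\times\R^{n-d}$, where $\Gamma_\tau$ is a leaf of
a cone of the family. The convergence is smooth, with multiplicity one, away
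from the singular set of the limit.
\end{definition}

\section{Statement of the results}

Concerning (P-1), we prove:

\begin{theorem}\label{th:1}
Let $N$ be an admissible minimal hypersurface with strictly minimizing
singularities, which is nondegenerate up to isometries. Then its index $m$ is
finite and, for every small $\e>0$, there is a critical point $u_\e$ of $E_\e$
such that
\begin{itemize}
\item[(i)] $u_\e\to\pm1$ uniformly on compact subsets of $M^\pm$;
\item[(ii)] the measures $(\e|\nabla u_\e|^2+\e^{-1}W(u_\e))\,dv_g$ converge to
$2c_\star$ times the area measure of $N$;
\item[(iii)] the Morse index of $u_\e$ is equal to $m$.
\end{itemize}
\end{theorem}

Concerning (P-2), we prove:

\begin{theorem}\label{th:2}
Let $N$ be an admissible constant mean curvature hypersurface with strictly
minimizing singularities, which is volume-nondegenerate up to isometries. Then
its volume-index $m$ is finite and, for every small $\e>0$, there is a critical
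point $u_\e$ of $E_\e$ under the constraint $V(u)=|M^+|-|M^-|$ which satisfies
{\rm(i)--(iii)}, the Morse index being that of the constrained problem. The
constant $\lambda$ in \eqref{eq:AC} tends to $-\frac12c_\star h$.
\end{theorem}

For $S=\emptyset$ these statements contain Theorems 4.1 and 4.2 of \cite{PR}.
The next result makes the assumption on the singularities explicit. It does not
require $N$ to be locally minimizing a priori.

\begin{theorem}\label{th:3}
An admissible minimal or constant mean curvature hypersurface which is modelled
on a finite family of strict cones has strictly minimizing singularities.
\end{theorem}

Here are three situations to which the theorems apply. In the first two, $N$ is
stationary as a varifold, so that Allard's theorem gives the smooth convergence
required in Definition~\ref{de:mod}.

\begin{enumerate}
\item {\em Isolated singularities.} Assume that, at each point of $S$, some
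tangent cone is a strict cone of $\R^{n+1}$ with multiplicity one. Then $S$ is
finite and Definition~\ref{de:mod} holds, by the uniqueness theorem of
\cite{Si1}. It also holds for the product of $N$ with a closed manifold.

\item {\em Fractal singular sets.} Fix a strict cone $\bC$. Assume that, about
each $p\in S$, there are smooth coordinates, orthonormal at $p$, in which $N$
lies on one closed side of $\bC\times\R^k$ and has this cylinder as a
multiplicity one tangent cone. By the Liouville theorem of N.~Edelen and
G.~Sz\'ekelyhidi \cite{ES}, a nonzero stationary integral varifold on one side
of $\bC\times\R^k$, whose density at infinity is less than twice that of $\bC$,
is some $\Gamma_\tau\times\R^k$. This identifies the blow-ups whose centers
stay at bounded rescaled distance from the axis, and it follows that the others
are flat or empty. So Definition~\ref{de:mod} holds.

The hypersurfaces which L.~Simon \cite{Si2} builds from a minimizing quadratic
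cone are of this kind, and their singular set is an arbitrary closed set
$K\subset\R^k$. They yield closed examples when $K$ is compact. Double a large
ball with transverse boundary, keep the metric near both copies of $K$, and
restore minimality elsewhere by \eqref{eq:conf} with $j=1$. By \eqref{eq:conf}
with $j=2$ and \eqref{eq:hardy} below, we can make $Q$ coercive. If we then
subtract $s\chi$ from $H_1$, where $\chi\geq0$ is a bump function, $N$ is
nondegenerate for $s$ outside a discrete set, and its index tends to infinity
with $s$.

\item {\em The round sphere.} Let $N\subset S^{n+1}$, $n\geq8$, be the
suspension of a minimal product of two spheres in $S^n$. Separation of
variables shows that all the Jacobi fields come from rotations, because
$\gamma\in(-2,-1)$ is not an integer. Hence Theorem~\ref{th:1} applies.
\end{enumerate}

One could hope that finite index and nondegeneracy suffice in
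Theorem~\ref{th:1}. This is false.

\begin{theorem}\label{th:4}
There are a smooth metric on $S^8$ and an admissible minimal hypersurface $N$
with the following properties.
\begin{itemize}
\item[(a)] $S$ consists of two points. Near each of them the metric is flat and
$\overline N$ is the minimal cone over $S^1\times S^5$.
\item[(b)] $Q(\phi)\geq c\int_N\phi^2d_S^{-2}$ on $C^\infty_c(N)$ for some
$c>0$. In particular $N$ is stable and nondegenerate.
\item[(c)] Whatever the potential $W$, there is no sequence of critical points
$u_j:S^8\to[-1,1]$ of $E_{\e_j}$, with $\e_j\to0$, such that $|u_j|\to1$
locally uniformly off $\overline N$ and $u_j^{-1}(0)\to\overline N$ in
Hausdorff distance.
\end{itemize}
\end{theorem}

No bound on the energy, the index or the multiplicity is assumed in (c). For
$W=(1-u^2)^2$, every critical point takes its values in $[-1,1]$.

\section{Comments}

\begin{enumerate}
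\item The minimal cone over $S^p\times S^q$ is stable exactly when $p+q\geq6$,
and it is then strict unless $\{p,q\}=\{1,5\}$ \cite{HS,Zh}. In this last case
it minimizes on one side only \cite{Lin}. So, for isolated singularities
modelled on a stable quadratic cone, the theorem of \cite{PR} holds in general
if and only if the cone is minimizing.

\item Proposition~\ref{pr:mm} extends the strong minimax property of B.~White
\cite{Wh}. For minimal hypersurfaces with isolated singularities and strict
tangent cones, a property of this kind is due to Z.~Wang \cite{Wa}, whose work
is the closest to ours. He uses it to show that such hypersurfaces persist when
the metric is perturbed, and he shows that persistence may fail for other
cones. Theorem~\ref{th:4} exploits the same phenomenon, the perturbation being
the term of order $\e^2$ in the equation of the interface.

\item Perturbing the leaves of a strict cone into barriers is an idea of
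\cite{HS}, also used in \cite{Sm,ES}. For the cones themselves, a quantitative
characterization of strictness is given by G.~Niu \cite{Niu}. The minimizing
property of Simon's examples is studied by Z.~Liu \cite{Liu2}.

\item $\Gamma$-convergence alone does not produce critical points close to a
given saddle point \cite{JS}. In \S8 we first maximize the energy over a finite
dimensional family of diffeomorphisms, and only then minimize locally as in
\cite{KS}. Concavity along such families is borrowed from F.~C.~Marques and
A.~Neves \cite{MN}. No approximate solution near $S$ is needed.

\item We do not know whether \eqref{eq:SM} can be weakened to $\cA(F)\geq0$. To
our knowledge it is still open whether every nonflat regular minimizing
hypercone is strict. We do not address the uniqueness of $u_\e$ or its shape
near $S$.
\end{enumerate}

\section{The linear problem}

In \S\S6--8 we treat Theorems \ref{th:1} and \ref{th:2} together, and refer to
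them as the free case and the constrained case. We fix $c_0$ and $U$ as in
\eqref{eq:SM}.

Let $r>0$ be so small that $r^2\leq c_0/2$ and $\{d_S\leq2r\}\subset U$. Let
$\alpha$ be the truncation to $[0,\frac\pi2]$ of the function
$\frac\pi2+r\log(d_S/r)$ on $N$, and set
\begin{equation}\label{eq:cut}
\theta:=\cos\alpha,\qquad\zeta:=\sin\alpha .
\end{equation}
Then $|\nabla\alpha|\leq r/d_S$. Moreover $\theta=0$ where $d_S\geq r$, and
$\zeta=0$ where $d_S\leq r':=re^{-\pi/(2r)}$.

Applying \eqref{eq:SM} to small graphs, we find
$Q(\phi)\geq c_0\int_N\phi^2d_S^{-2}$ when $\phi$ has compact support in
$N\cap U$. For any $\phi\in C_c^\infty(N)$ we have
$Q(\phi)=Q(\theta\phi)+Q(\zeta\phi)-\int_N|\nabla\alpha|^2\phi^2$. Since
$\zeta$ has compact support, this and the trace inequality give
\begin{equation}\label{eq:hardy}
Q(\phi)+C_r\int_N\zeta^2\phi^2\geq\frac{c_0}2\int_N\frac{\phi^2}{d_S^2}
+\frac12\int_N|\nabla(\zeta\phi)|^2 .
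\end{equation}
For a large fixed $C_1$, let $\cX$ be the completion of $C^\infty_c(N)$ for the
norm $\|\phi\|^2:=Q(\phi)+C_1\int_N\phi^2$. By \eqref{eq:hardy}, this norm
controls $\int_N\phi^2d_S^{-2}$ and the $H^1$ norm on each compact subset of
$N$. Hence the natural map $\cX\to L^2(N)$ is compact. It is also injective,
since an element of its kernel vanishes in $H^1_{loc}$ and is thus orthogonal
to $C_c^\infty(N)$.

\begin{lemma}\label{le:lin}
The number $m$ is finite. There are $\ell\geq m$ and functions
$\omega_i\in C^\infty(M)$, $\phi_i\in C^\infty(N)$, indexed by
$I=\{1,\dots,\ell\}$ in the free case and by $I=\{0,\dots,\ell\}$ in the
constrained case, such that:
\begin{itemize}
\item[(a)] $\phi_i\in C_c^\infty(N)$ for $i\leq m$, and $Q$ is negative
definite on the span of $\phi_1,\dots,\phi_m$. For $i>m$, $\phi_i=g(X_i,\nu)$
for some Killing field $X_i$ tangent to $\del M$.
\item[(b)] In the constrained case, $\omega_0=1$, $\int_N\phi_0=1$ and
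$\int_N\phi_i=0$ for $i\geq1$.
\item[(c)] The matrix $\big(\int_N\omega_i\phi_j\big)_{i,j\in I}$ is
invertible.
\item[(d)] There are $\Lambda,c_1>0$ such that
$Q(\phi)+\Lambda\sum_{i\in I}\big(\int_N\omega_i\phi\big)^2\geq c_1\|\phi\|^2$
on $\cX$.
\end{itemize}
\end{lemma}

\begin{proof}
Diagonalize $Q$ with respect to the $L^2$ product, on $\cX$ in the free case
and on its subspace of functions of mean zero in the constrained case. There
are finitely many negative eigenvalues, and by density their number is $m$. Let
$e_1,\dots,e_m$ be corresponding orthonormal eigenfunctions and let
$e_{m+1},\dots,e_\ell$ be an orthonormal basis of the kernel. By elliptic
regularity and our nondegeneracy assumption, the latter come from Killing
fields. In the constrained case put $e_0=1$, and pick any
$\phi_0\in C_c^\infty(N)$ with integral $1$.

The form $Q$ is coercive on the closed subspace of finite codimension where all
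the $\int_Ne_i\phi$ vanish. So (c) and (d) hold, for large $\Lambda$, with
$e_i$ in place of $\omega_i$ and, for $i\geq1$, of $\phi_i$. These conditions
are open. It remains to take for $\omega_i$, $i\geq1$, a smooth extension of a
function of $C^\infty_c(N)$ which is $L^2$ close to $e_i$, and for $\phi_i$,
$1\leq i\leq m$, a function of $C^\infty_c(N)$ which is close to $e_i$ in
$\cX$, with mean zero in the constrained case.
\end{proof}

\section{A minimax property of the area}

We set $\Pi_i(F):=\int_M\omega_i(\one_F-\one_{M^-})$ and
$\Pi:=(\Pi_i)_{i\in I}$.

\begin{lemma}\label{le:alm}
There is $\Lambda_0>0$ such that $\cA(F)\geq-\Lambda_0|F\triangle M^-|$ for all
$F$. Moreover $|B|^2\leq C\int_Bd_N$ for every measurable $B\subset M$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function supported in $U$ and equal to $1$ near $S$. Put
$v_1:=\chi\one_F+(1-\chi)\one_{M^-}$ and $v_2:=(1-\chi)\one_F+\chi\one_{M^-}$.
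Then
\[
|Dv_1|(M)+|Dv_2|(M)\leq P(F)+|N|+C|F\triangle M^-|.
\]
The superlevel sets of $v_1$ differ from $M^-$ only in
$U\cap(F\triangle M^-)$. So \eqref{eq:SM} and the coarea formula give
$|Dv_1|(M)\geq|N|-|h||F\triangle M^-|$. Next, let $\xi$ be a smooth vector
field tangent to $\del M$, with $|\xi|\leq1$ and $\xi=\nu$ on
$N\cap\operatorname{supp}(1-\chi)$. The measure $|Dv|+\xi\cdot Dv$ is
nonnegative. For $v=\one_{M^-}$ it is carried by the interior of $\{\chi=1\}$,
where $v_2=\one_{M^-}$. Hence its mass for $v=v_2$ is at least its mass for
$v=\one_{M^-}$. Integrating by parts, we get
$|Dv_2|(M)\geq|N|-C|F\triangle M^-|$. This proves the first claim.

Thus $M^-$ is an almost minimizer of the perimeter, and the usual density
estimate gives $|N\cap B_s(x)|\geq cs^n$ for $x\in\overline N$ and $s\leq1$. By
a covering argument, $|\{d_N<s\}|\leq Cs$. Therefore
$|B|\leq Cs+s^{-1}\int_Bd_N$ for all $s>0$, and we optimize in $s$.
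\end{proof}

\begin{proposition}\label{pr:mm}
There is $\beta>0$ such that $\cA(F)>0$ whenever $\Pi(F)=0$ and
$0<|F\triangle M^-|\leq\beta$.
\end{proposition}

\begin{proof}
Assume that $\Pi(F_j)=0$, $\cA(F_j)\leq0$ and $0<a_j:=|F_j\triangle M^-|\to0$.

\smallskip\noindent{\bf Step 1.} Following the selection principle of
\cite{CL,AFM}, let $G_j$ minimize
\[
F\longmapsto\cA(F)+|\Pi(F)|+2\Lambda_0\big||F\triangle M^-|-a_j\big| .
\]
The minimum is nonpositive. Hence
\begin{equation}\label{eq:sel}
\cA(G_j)+|\Pi(G_j)|\leq0,
\end{equation}
and Lemma~\ref{le:alm} gives $\frac23a_j\leq|G_j\triangle M^-|\leq2a_j$. In
addition $P(G_j)\leq P(F)+C|F\triangle G_j|$ for all $F$, with $C$ independent
of $j$. For such almost minimizers, $L^1$ convergence implies Hausdorff
convergence of the boundaries, and $C^1$ convergence near the regular points of
the limit. See \cite[Part III]{Mag} for interior points and \cite{DM} for
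points of $\del M$.

Fix a small $r$, and let $\theta,\zeta$ be given by \eqref{eq:cut}. Let
$K\subset N$ be a compact domain containing $N\cap\{d_S\geq r'/2\}$. We drop
the index $j$. In a fixed tube over $K$, the set $G$ is given by $t<u(y)$,
where $\|u\|_{C^1(K)}\to0$. The rest of $G\triangle M^-$ lies in $\{d_S<r'\}$.
Let $G^\theta$ be obtained from $G$ by replacing $u$ with $\theta u$. Then
$G^\theta\triangle M^-\subset U$, and so
\begin{equation}\label{eq:a1}
\cA(G^\theta)\geq c_0\cD(G^\theta).
\end{equation}
Below, $C$ does not depend on $r$ or $j$, and $o(1)$ tends to $0$ as
$j\to\infty$ with $r$ fixed. Integrating in $t$, we find
\begin{equation}\label{eq:a2}
\int_K\frac{u^2}{d_S^2}\leq4\cD(G),\qquad
\cD(G)\leq\cD(G^\theta)+\int_K\frac{\zeta^2u^2}{d_S^2}
\leq\cD(G^\theta)+C\|\zeta u\|^2<\infty .
\end{equation}

\smallskip\noindent{\bf Step 2.} The contribution of the tube to $\cA(G)$ is
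$\int_K(J(u)+R(y,u,\nabla u))$. Here $R$ is smooth and vanishes to third order
at $(u,\nabla u)=0$, and
\[
J(u)=\tfrac12|\nabla u|^2+u\,b\cdot\nabla u+b'u^2
\]
with smooth $b,b'$. We have $\int_KJ(\zeta u)=\frac12Q(\zeta u)$ and, pointwise,
\[
J(u)-J(\theta u)=J(\zeta u)-\tfrac12|\nabla\alpha|^2u^2 .
\]
Put $p:=(u,\nabla u)$ and $p':=(\theta u,\nabla(\theta u))$. As
$1-\theta\leq\zeta^2$ and $|\nabla\theta|\leq C_r\zeta$, we have
$|p-p'|\leq\zeta^2|p|+C_r\zeta|u|$. Therefore
\[
|R(y,p)-R(y,p')|\leq C_r|p|^2\big(\zeta^2|p|+\zeta|u|\big)
\leq o(1)\big(|\nabla(\zeta u)|^2+u^2\big).
\]
Using \eqref{eq:a2}, we obtain
\begin{equation}\label{eq:a3}
\cA(G)\geq\cA(G^\theta)+\tfrac12Q(\zeta u)-(2r^2+o(1))\cD(G)
-o(1)\|\zeta u\|^2 .
\end{equation}

\smallskip\noindent{\bf Step 3.} The part of $G\triangle M^-$ which does not
lie over $\{\zeta=1\}$ is contained in $\{d_S\leq2r\}$. By Lemma~\ref{le:alm},
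its volume is at most $Cr\cD(G)^{1/2}$. The same bound then holds for the
integral of $|u|$ over $K\cap\{\zeta<1\}$, whence
\[
\Big|\Pi_i(G)-\int_N\omega_i\zeta u\Big|^2\leq(Cr^2+o(1))\cD(G).
\]
We combine this with \eqref{eq:a1}, \eqref{eq:a3} and Lemma~\ref{le:lin}(d):
\[
\cA(G)+\Lambda|\Pi(G)|^2\geq c_0\cD(G^\theta)
+\big(\tfrac{c_1}2-o(1)\big)\|\zeta u\|^2-(Cr^2+o(1))\cD(G).
\]
If $r$ is small and $j$ is large, \eqref{eq:a2} shows that the right hand side
is at least $c\,\cD(G)>0$. Since $\Pi(G)\to0$, this contradicts \eqref{eq:sel}.
\end{proof}

\section{The nonlinear problem}

\subsection{Moving the interface}

We modify $W$ outside a small neighborhood of $[-1,1]$, so that $W''(u)$ is
positive for $|u|\geq1$ and constant for large $|u|$. We shall check that the
solutions do not see this change. The functional $\cE_\e:=E_\e/(2c_\star\e)$ is
now $C^2$ on $H^1(M)$. We use the Modica-Mortola theorem \cite{Mod} in the
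following form. Families with $\cE_\e$ bounded subconverge in $L^1$ to
functions $1-2\one_F$, the lower limit of $\cE_\e$ is then at least $P(F)$, and
this value is attained by some family.

Put $u_0:=1-2\one_{M^-}$ and $\Pi_i(u):=\frac12\int_M\omega_i(u_0-u)$, so that
$\Pi(1-2\one_F)=\Pi(F)$. For $i\leq m$ let $X_i:=\chi(t)\phi_i(y)Y$, where
$\chi$ is a cutoff function equal to $1$ near $0$. All the fields $X_i$,
$i\in I$, are smooth on $M$ and tangent to $\del M$. On $N$ they satisfy
\begin{equation}\label{eq:X}
g(X_i,\nu)=\phi_i,\qquad g(\nabla_\nu X_i,\nu)=0 .
\end{equation}
For $z\in\R^I$, let $\Psi_z$ be the flow of $\sum z_iX_i$ at time $1$, and let
$u^z:=u\circ\Psi_z^{-1}$. A change of variables shows that $\cE_\e(u^z)$ is the
energy of $u$ for the metric $\Psi_z^*g$, so it is $C^2$ on $H^1\times\R^I$.
Likewise $\Pi(u^z)$ is smooth on $L^1\times\R^I$. Its derivative in $z$ at
$(u_0,0)$ is the matrix of Lemma~\ref{le:lin}(c). By the inverse function
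theorem,
\begin{equation}\label{eq:restore}
\text{if $\|u-u_0\|_{L^1}$ is small, then $\Pi(u^z)=0$ for some $z$ with
$|z|\leq C|\Pi(u)|$.}
\end{equation}

We call a family $(v_\e)$ {\em well prepared} if $v_\e\to u_0$ in $L^1$ and
$\cE_\e(v_\e)\to|N|$. The next lemma is a variant of a computation of N.~Q.~Le
\cite{Le}.

\begin{lemma}\label{le:wp}
A well prepared family satisfies conclusion {\rm(ii)} of Theorem~\ref{th:1}.
The functions $z\mapsto\cE_\e(v_\e^z)$ converge smoothly near $0$ to a function
$e$ which does not depend on the family, and
$e(z)=P(\Psi_z(M^-))+O(|z|^4)$.
\end{lemma}

\begin{proof}
For a smooth symmetric form $a$ on $T^*M$ and a smooth function $b$, put
\[
L_\e(a,b):=\frac1{2c_\star}\int_M\big(\e\,a(dv_\e,dv_\e)
+\e^{-1}b\,W(v_\e)\big).
\]
If $a$ and $b$ are positive, the arithmetic-geometric mean inequality and the
lower semicontinuity of the total variation give
$\liminf L_\e(a,b)\geq\int_N\sqrt{b\,a(\nu^\flat,\nu^\flat)}$. We apply this to
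$(g^{-1}+sa,1+sb)$, use $L_\e(g^{-1},1)\to|N|$, and let $s\to0^\pm$. For all
$a,b$ we get
\[
L_\e(a,b)\longrightarrow\tfrac12\int_N\big(a(\nu^\flat,\nu^\flat)+b\big).
\]
This proves (ii). It also gives pointwise convergence to
$e(z)=\frac12\int_Nb_z(p_z^2+1)$, where $b_z$ is the Jacobian of $\Psi_z$ and
$p_z$ is the norm of $\nu^\flat$ for $\Psi_z^*g$. The convergence is smooth,
since each derivative in $z$ is bounded by a multiple of $\cE_\e(v_\e)$.
Finally $P(\Psi_z(M^-))=\int_Nb_zp_z$, and $p_z=1+O(|z|^2)$ by \eqref{eq:X}.
\end{proof}

For $x\in\R^m$ small and $u$ close to $u_0$ in $L^1$, we define
$z(u,x)\in\R^I$ by $z_i=x_i$ for $1\leq i\leq m$ and $z_i=0$ for $i>m$. In the
constrained case, $z_0$ is the small solution of $\Pi_0(u^z)=0$. The map
$z(u,x)$ is smooth and independent of $\e$, and $z(u,0)=0$ if $\Pi(u)=0$. Put
\[
G_\e(u,x):=\cE_\e\big(u^{z(u,x)}\big),\qquad G_0(x):=e(z(u_0,x)).
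\]
Either $h=0$ or the volume is preserved, so
$G_0(x)=|N|+\cA(\Psi_{z(u_0,x)}(M^-))+O(|x|^4)$. By Lemma~\ref{le:lin}(a) and
(b), $0$ is a critical point of $G_0$ with negative definite Hessian
$Q(\sum x_i\phi_i)$. We fix $\varrho>0$ so small that $D^2G_0<0$ for
$|x|\leq\varrho$. Reducing $\beta$ if necessary, we define
\[
I_\e(u):=\max_{|x|\leq\varrho}G_\e(u,x),\qquad
\mathcal C:=\{u\in H^1(M):\ \Pi(u)=0,\ \|u-u_0\|_{L^1}\leq\beta\}.
\]

\subsection{The proof of Theorems \ref{th:1} and \ref{th:2}}\

\smallskip\noindent{\bf Step 1. Minimization.} On the weakly closed set
$\mathcal C$ we have $I_\e\geq\cE_\e$. Each $G_\e(\cdot,x)$ is sequentially
weakly lower semicontinuous, because the metrics $\Psi_{z(u,x)}^*g$ converge
smoothly along weakly convergent sequences. The same is then true of $I_\e$.

By \eqref{eq:restore} and Lemma~\ref{le:wp}, $\mathcal C$ contains a well
prepared family, along which $I_\e\to\max G_0=|N|$. So, for small $\e$, $I_\e$
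has a minimizer $v_\e$ in $\mathcal C$, and $\limsup\cE_\e(v_\e)\leq|N|$. Any
limit $1-2\one_F$ of these minimizers satisfies $\Pi(F)=0$, $\cA(F)\leq0$ and
$|F\triangle M^-|\leq\beta$. Proposition~\ref{pr:mm} forces $F=M^-$. Hence
$(v_\e)$ is well prepared, and the $L^1$ constraint is not active.

Consequently $G_\e(v_\e,\cdot)\to G_0$ in $C^2$. For small $\e$, this function
has a unique maximum point, which is nondegenerate and tends to $0$. By the
implicit function theorem, the maximum point $x(u)$ of $G_\e(u,\cdot)$ is
unique and of class $C^1$ for $u$ near $v_\e$ in $H^1$. We write
\[
\hat z(u):=z(u,x(u)),\qquad z_\e:=\hat z(v_\e)\to0,\qquad
u_\e:=v_\e^{z_\e}.
\]
The family $(u_\e)$ is well prepared, so (ii) holds. In the constrained case,
$V(u_\e)=V(u_0)$.

\smallskip\noindent{\bf Step 2. The equation.} We write $v=v_\e$. In the free
case put $\mu=0$ and $\cF(u,z):=\cE_\e(u^z)$. In the constrained case put
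$\cF(u,z):=(\cE_\e-\mu\Pi_0)(u^z)$, where $\mu$ is chosen so that
$\del_{z_0}\cF(v,z_\e)=0$. Lemma~\ref{le:wp} shows that $\mu\to h$. Since
$x(v)$ is an interior maximum point, $\del_{z_j}\cF(v,z_\e)=0$ for all
$j\leq m$. Now $I_\e(u)=\cF(u,\hat z(u))$ near $v$, and so there are
multipliers $\mu_i$ such that
\begin{equation}\label{eq:EL}
\del_u\cF(v,z_\e)=\sum_{i\in I}\mu_i\,D\Pi_i .
\end{equation}
This is a semilinear Neumann problem with a Lipschitz nonlinearity, so $v$ is
smooth.

For $j\leq m$ let $Y_j:=(D\Psi_z)^{-1}\del_{z_j}\Psi_z$ at $z=z_\e$. For $j>m$
let $Y_j:=\Psi_{z_\e}^*X_j$. The left hand side of \eqref{eq:EL} vanishes on
every function $Y_jv$. For $j\leq m$ this is because
$\del_{z_j}(v^z)=-(Y_jv)^z$. For $j>m$ it is because isometries preserve
$\cE_\e$ and $V$. On the other hand, $Y_j\to X_j$ smoothly, and
\[
-D\Pi_i[Y_jv]=-\frac12\int_Mv\,\dv(\omega_iY_j)\longrightarrow
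\int_N\omega_i\phi_j .
\]
The limit matrix is invertible. Hence all the $\mu_i$ vanish, and moreover
\begin{equation}\label{eq:split}
H^1(M)=\ker D\Pi\oplus\bigoplus_{j\in I}\R\,Y_jv .
\end{equation}
Thus $u_\e$ solves \eqref{eq:AC} with $\lambda=-\frac12c_\star\mu$ and zero
Neumann data. The maximum principle gives $|u_\e|\leq1+C\e$, so the
modification of $W$ plays no role. Elliptic estimates give
$|\nabla v|\leq C/\e$.

\smallskip\noindent{\bf Step 3. The Morse index.} Let
$B:=\del_u^2\cF(v,z_\e)$. Let $T:=H^1(M)$ in the free case and
$T:=\{\varphi:V(\varphi^{z_\e})=0\}$ in the constrained case. We have to
compute the index of $B$ on $T$. Since $u_\e$ is a smooth critical point, the
chain rule and a density argument show that the Hessian of $\cF$ at $(v,z_\e)$
in the direction $(\varphi,\dot z)$ is $B(\varphi-\sum\dot z_jY_jv)$.

The directions $(0,\del_xz\cdot\dot x)$ provide a subspace of $T$ of dimension
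$m$ on which $B$ is negative definite, because $\del_x^2G_\e<0$. Conversely, if
$\varphi\in\ker D\Pi$, the function
$\varphi-\sum_{j\leq m}D\hat z_j[\varphi]\,Y_jv$ belongs to $T$. The form $B$
is nonnegative on it, since $v$ minimizes $I_\e$. For $j>m$, $Y_jv$ belongs to
$T$ and to the kernel of $B$. By \eqref{eq:split}, these functions together
span a subspace of codimension $m$ in $T$, on which $B\geq0$. This proves
(iii).

\smallskip\noindent{\bf Step 4. Uniform convergence.} We prove a density
estimate in the spirit of \cite{CC}. Fix a compact subset of $M^+$, the case of
$M^-$ being similar. Let $B_r$, $r\leq r_0$, be balls centered at one of its
points, taken in a chart which flattens $\del M$. The constants below do not
depend on $\e$, $r$ or the center.

We claim that, if $|w|\leq2$ and $w=v$ outside $B_r$, then
\begin{equation}\label{eq:QM}
\cE_\e(v;B_r)\leq C\cE_\e(w;B_r)+Cr^{n+1}.
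\end{equation}
We may assume that $\cE_\e(w)\leq\cE_\e(v)$. By \eqref{eq:restore}, there is
$z'$ with $|z'|\leq Cr^{n+1}$ and $\tilde w:=w^{z'}\in\mathcal C$. Let $x$
maximize $G_\e(\tilde w,\cdot)$ and let $z:=z(v,x)$. Since
$|V(\tilde w^z)-V(v^z)|\leq Cr^{n+1}$, we have
$|z(\tilde w,x)-z|\leq Cr^{n+1}$. Therefore
\[
\cE_\e(v^z)\leq I_\e(v)\leq I_\e(\tilde w)=G_\e(\tilde w,x)
\leq\cE_\e(w^z)+Cr^{n+1}.
\]
Cancelling the contributions of $M\setminus B_r$, we get \eqref{eq:QM}.

Put $\Theta(r):=r^{-n}\cE_\e(v;B_r)$ and
$\vartheta(r):=|B_r\cap\{v<0\}|/|B_r|$. We have
$(1-v)^2\leq CW(v)+C\one_{\{v<0\}}$, and $W(w)\leq C(1-w)^2$ for $|w|\leq2$. We
apply \eqref{eq:QM} to $w=v+\chi(1-v)$, where $\chi$ decreases from $1$ to $0$
across an annulus of width $\e$ in $B_r\setminus B_{r/2}$, using the ball
bounded by the outer sphere of this annulus. Averaging over about $r/(2\e)$
disjoint annuli, we obtain, for $r\geq4\e$,
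\begin{equation}\label{eq:it1}
\Theta(r/2)\leq C_2\Big(\frac\e r\Theta(r)+\vartheta(r)+r\Big).
\end{equation}
By the coarea formula, some set $\{v<s\}$ with $0<s<\frac12$ has perimeter at
most $C\cE_\e(v;B_r)$ in $B_r$. The volume of $B_r\cap\{0\leq v\leq\frac12\}$
is at most $C\e\,\cE_\e(v;B_r)$. So the relative isoperimetric inequality gives
\begin{equation}\label{eq:it2}
\min\{\vartheta(r),1-\vartheta(r)\}\leq
C\Big(\Theta(r)^{1/n}+\frac\e r\Big)\Theta(r).
\end{equation}
Choose $r_0$ small and $R$ large. By (ii) and the $L^1$ convergence, the
inequalities
\[
\Theta(r)\leq4C_2r,\qquad\vartheta(r)\leq\tfrac12
\]
hold at $r=r_0$ when $\e$ is small. If they hold at some $r\in[R\e,r_0]$, then
\eqref{eq:it1} and \eqref{eq:it2} give
$\Theta(r/2)\leq\frac14\Theta(r)+C_2r$ and
$\vartheta(r/2)\leq C\vartheta(r)\leq\frac12$, so they hold at $r/2$. We thus
reach a radius $r\in[R\e,2R\e]$ for which the mean of $(1-v)^2$ over $B_r$ is
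$O(\e)$. As $|\nabla v|\leq C/\e$, the value of $v$ at the center tends to $1$,
uniformly. Since $\Psi_{z_\e}$ tends to the identity, (i) follows. \qed

\section{Sub-calibrations}

\subsection{The leaves of a strict cone}

\begin{lemma}\label{le:leaf}
Let $\Gamma=\Gamma_\tau$ be a leaf of a strict cone $\bC\subset\R^{d+1}$, and
put $r_\tau:=r+|\tau|^{1/(1-\gamma)}$. On $\{r_\tau>0\}$ there is a $C^1$
vector field $\xi$ with $|\xi|\leq1$, which has length $1$ near $\Gamma$ and is
normal to $\Gamma$, such that
\[
|\nabla\xi|\leq C/r_\tau,\qquad
\pm\dv\xi\geq c\operatorname{dist}(\cdot,\Gamma)/r_\tau^2 .
\]
The sign is $+$ on the side into which $\xi$ points and $-$ on the other side.
The constants only depend on $\bC$.
\end{lemma}

\begin{proof}
Let $f$ be the function equal to $\sigma$ on $\Gamma_\sigma$. It is homogeneous
of degree $1-\gamma$. By \eqref{eq:HS}, near the link and for small $\sigma$,
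$\Gamma_\sigma$ is the graph of a function which is $C^1$ in $\sigma$, as are
all its tangential derivatives, and whose $\sigma$-derivative at $\sigma=0$ is
$r^\gamma\varphi_1>0$. Hence $f$ and $\xi_0:=\nabla f/|\nabla f|$ are $C^1$
away from $0$. Moreover $\dv\xi_0=0$, and $J:=1/|\nabla f|$ is comparable to
$r^\gamma$.

For a function $b$, let $\nabla^Tb$ be its gradient along the leaves and let
$Z:=r^\gamma\nabla^Tb$. On each leaf,
\[
\dv Z=J^{-1}\dv_{\Gamma_\sigma}(Jr^\gamma\nabla^Tb).
\]
If $b=\log r$, this equals $(d-2+2\gamma)r^{\gamma-2}>0$ on $\bC$. By
continuity and homogeneity, it is positive on $\Gamma_{\pm1}\cap\{r\geq R\}$
for large $R$. On $\Gamma_{\pm1}\cap\{r\leq3R\}$, solve
$\dv_{\Gamma_{\pm1}}(Jr^\gamma\nabla^Tb_0)=1$ with zero boundary values. There
we replace $\log r$ by a regularized maximum of $\log r$ and
$\log(2R)+\eta b_0$, with $\eta>0$ small. The result is a strict subsolution
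$b$ on $\Gamma_{\pm1}$, equal to $\log r$ outside a compact set. Extend it by
$b(sx)=b(x)+\log s$. Then $b$ is smooth on $\R^{d+1}\setminus\{0\}$. The field
$Z$ is $C^1$, homogeneous of degree $\gamma-1$ and orthogonal to $\xi_0$, and
$\dv Z\geq cr^{\gamma-2}$.

By scaling and symmetry we may assume that $\tau\in\{0,1\}$. If $\tau=0$, put
$\chi\equiv1$. If $\tau=1$, fix a small ball $B$ about $0$ such that $3B$
misses $\Gamma$, and a nondecreasing $\chi$ such that $\chi(b)=0$ near $0$ and
$\chi(b)=1$ outside $B$. Set
\[
Z':=(f-\tau)\chi(b)Z,\qquad
\xi:=\frac{\xi_0+\lambda Z'}{\sqrt{1+\lambda^2|Z'|^2}} .
\]
We have $|\nabla Z'|\leq C/r$ and
$\dv Z'=(f-\tau)(\chi\dv Z+\chi'r^\gamma|\nabla^Tb|^2)$. Differentiating the
denominator contributes at most
$C\lambda^2|Z'||\nabla Z'|\leq C\lambda^2\chi|f-\tau|r^{\gamma-2}$ to
$\dv\xi$. So, for a small fixed $\lambda>0$,
\[
\pm\dv\xi\geq c\,\chi(b)\,|f-\tau|\,r^{\gamma-2}.
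\]
As $|\nabla f|$ is comparable to $r^{-\gamma}$, we have
$|f-\tau|r^\gamma\geq c\operatorname{dist}(\cdot,\Gamma)$, outside $B$ if
$\tau=1$. This ends the proof when $\tau=0$.

When $\tau=1$, we replace $\xi$ by $(1-\eta\chi_1)\xi-\eta\chi_1x$, where
$\chi_1$ is a cutoff function supported in $2B$ and equal to $1$ on $B$. For
small $\eta>0$, the new field has length at most $1$, and its distributional
divergence is at most $-c$ in $2B$. Finally, near $0$ we interpolate between
this field and a fine mollification of it. This keeps both properties, since
the field is continuous where the interpolation takes place.
\end{proof}

\subsection{The proof of Theorem \ref{th:3}}

We may assume that $S\neq\emptyset$. With the convention $|A_N|^{-1}=0$ on $S$,
put
\[
\rho(x):=\inf_{y\in\overline N}\big(d(x,y)+|A_N(y)|^{-1}\big).
\]
This function is $1$-Lipschitz and positive off $S$, and $d_N\leq\rho\leq d_S$.
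For $L\geq1$ let $K_L(x):=B_{L\rho(x)}(x)\cap\{\rho\geq\rho(x)/L\}$.

\smallskip\noindent{\bf Step 1.} We claim that there are $c,C>0$, depending
only on the family of cones, with the following property. Given $L$, if
$x\notin S$ is close enough to $S$, then $K_L(x)$ carries a Lipschitz vector
field $\xi$ such that
\begin{equation}\label{eq:cal}
|\xi|\leq1,\qquad\xi=\nu\ \text{on }N,\qquad
\pm(\dv\xi-h)\geq c\,d_N/\rho^2\ \text{in }M^\pm,
\end{equation}
and $|\nabla\xi|\leq C/\rho$.

It is enough to prove this along a subsequence of any sequence $x_j$ with
$d_S(x_j)\to0$. Dilate by $1/\rho(x_j)$ about $x_j$ and apply
Definition~\ref{de:mod}. The limit is neither empty nor a hyperplane, because
the rescaled $\rho$ equals $1$ at $x_j$. So it is some
$\Gamma=\Gamma_\tau\times\R^{n-d}$. The rescaled functions $\rho$ converge
locally uniformly to the corresponding function of $\Gamma$, which is
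comparable to $r_\tau$. Hence the sets $K_L(x_j)$ stay in a compact set which
avoids the singular set of $\Gamma$.

Near this compact set, we identify $\Gamma$ with $N$ by diffeomorphisms which
preserve Fermi coordinates near $\Gamma$, and for which the rescaled metrics
$g_j$ converge smoothly to the Euclidean metric $g_0$. Let $\xi$ be the field
of Lemma~\ref{le:leaf}, constant along $\R^{n-d}$ and oriented by $\nu$. Put
$\xi_j:=(|\xi|_{g_0}/|\xi|_{g_j})\,\xi$, extended by $0$ where $\xi=0$. Then
$\xi_j-\xi\to0$ in Lipschitz norm.

Let $t$ be the signed distance to $\Gamma$. Near $\Gamma$ we have
$(g_j-g_0)(\del_t,\cdot)=0$ and $|\xi-\del_t|=O(|t|)$. So
$|\xi|_{g_0}/|\xi|_{g_j}-1$ and its gradient are $o(1)|t|$ as $j\to\infty$.
Next, the function
\[
\dv_{g_j}\xi-\dv_{g_0}\xi=\xi\big(\log(dv_{g_j}/dv_{g_0})\big)
\]
tends to $0$ in $C^1$, and on $\Gamma$ it equals the rescaled mean curvature
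$h_j$. Therefore $\dv_{g_j}\xi_j-h_j=\dv_{g_0}\xi+o(1)|t|$ on the whole compact
set. The claim follows.

\smallskip\noindent{\bf Step 2.} Let $T$ be large. Take a partition of unity on
$M\setminus S$ by functions of $\log\rho$, the $i$-th of which is supported in
$\{e^{-(i+1)T}\leq\rho\leq e^{-(i-1)T}\}$. Multiply the $i$-th function by a
partition of unity of $M$ at scale $Te^{-(i-1)T}$, with bounded overlap. We get
a locally finite Lipschitz partition of unity $(\chi_a)$ such that
$\sum|\nabla\chi_a|\leq C/(T\rho)$. Each $\chi_a$ is supported in a set
$K_L(x_a)$, where $L$ only depends on $T$.

If the support of $\chi_a$ meets a small enough neighborhood of $S$, Step 1
provides a field $\xi_a$ on $K_{2L}(x_a)$. On the intersection of two supports,
$|\xi_a-\xi_b|\leq Cd_N/\rho$. This is obvious where $d_N\geq\rho/2$, and
elsewhere we integrate along a shortest geodesic to $N$. Put
$\xi:=\sum\chi_a\xi_a$. Since $\sum\nabla\chi_a=0$,
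\[
\Big|\dv\xi-\sum\chi_a\dv\xi_a\Big|\leq\frac CT\,\frac{d_N}{\rho^2}.
\]
For $T$ large, $\xi$ therefore satisfies \eqref{eq:cal}, with $c/2$ in place of
$c$, on $U'\setminus S$, where $U'$ is a neighborhood of $S$ which misses
$\del M$.

\smallskip\noindent{\bf Step 3.} Let $S\subset U\Subset U'$ and
$F\triangle M^-\subset U$. Since $\mathcal H^n(S)=0$, there are smooth
functions $0\leq\eta_k\leq1$, vanishing near $S$, such that $\eta_k\to1$ off
$S$ and $\int_M|\nabla\eta_k|\to0$. The divergence theorem gives
\[
\int_M\eta_k(\one_F-\one_{M^-})(\dv\xi-h)\leq\cA(F)+o(1).
\]
By \eqref{eq:cal}, the inequality $\rho\leq d_S$ and Fatou's lemma,
$\frac c2\cD(F)\leq\cA(F)$. \qed

\section{A nondegenerate hypersurface which is not a limit interface}

We now prove Theorem~\ref{th:4}. For a function $\varphi$, we write
$H_j[\varphi]$ for the functions $H_j$ of its level sets, oriented by
$\nabla\varphi$. In particular
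$H_0[\varphi]=\dv(\nabla\varphi/|\nabla\varphi|)$. We say that a family of
hypersurfaces has {\em bounded geometry at scale $\rho$} if, after dilation by
$1/\rho(y)$ about any of their points $y$, the signed distance is smooth in a
ball of fixed radius, with uniform bounds on each derivative.

\subsection{The metric}

On $\R^2\times\R^6$ let $p$ and $q$ be the norms of the two components, and let
$\bC_0:=\{5p^2=q^2\}$. On this cone,
\begin{equation}\label{eq:roots}
\cL\,r^s=(s+2)(s+3)\,r^{s-2}.
\end{equation}
For a function of $(p,q)$,
\[
|\nabla\varphi|^3H_0[\varphi]=\varphi_{pp}\varphi_q^2
-2\varphi_{pq}\varphi_p\varphi_q+\varphi_{qq}\varphi_p^2
+|\nabla\varphi|^2\Big(\frac{\varphi_p}p+\frac{5\varphi_q}q\Big).
\]
We use $f_0:=(5p^2-q^2)p^{3/2}$ and $f_1:=(5p^2-q^2)q^2$. Functions of this
type serve as sub-calibrations in \cite{Liu1}. The formula yields
\begin{align}
|\nabla f_0|^3H_0[f_0]&=f_0\big(5+\tfrac{99}2f_0+\tfrac{27}8f_0^2\big)
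\qquad\text{on }\{p=1\},\label{eq:f0}\\
|\nabla f_1|^3H_0[f_1]&=200\,p^2q^2(5p^2-q^2)^2.\label{eq:f1}
\end{align}

Start with a rotationally symmetric metric on $M=S^8$ which is flat near the
poles. The suspension $N$ of the link of $\bC_0$ is minimal. Let $M^+$ be the
side which corresponds to $5p^2>q^2$. Let $r$ be smooth and positive on
$M\setminus S$, and equal to $d_S$ near $S$. Choose $f$ smooth on
$M\setminus S$, with $\pm f>0$ in $M^\pm$ and $\nabla f\neq0$ on $N$. Near each
pole we ask that $f$ be homogeneous of degree $7/2$, and equal to $f_0$ where
$q^2\leq6p^2$.

Write $H_0[f]=af$ and $\psi:=1/|\nabla f|$. On $N$ near $S$, $\psi$ is a
positive multiple of $r^{-5/2}$. For a function $k$ put
\[
\mathcal Tk:=\frac d{d\delta}\Big|_{\delta=0}H_0[f+\delta k]-ak .
\]
To first order, $\{f+\delta k=0\}$ is the normal graph of $-\delta k\psi$.
Computing its mean curvature in two ways, we find
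\begin{equation}\label{eq:T}
\mathcal Tk=\cL(k\psi)\quad\text{on }N,\qquad\text{and in particular}\quad
a=-\cL\psi .
\end{equation}

We now change the metric twice, away from $S$, by means of \eqref{eq:conf}.
Near $S$ we have $a\geq cr^{-9/2}$ on $N$, by \eqref{eq:f0}. Adding to $H_1$ a
large nonnegative function with compact support, we make this true on all of
$N$. Then
\[
Q(\phi)\geq\int_N\frac a\psi\,\phi^2\geq c\int_N\frac{\phi^2}{d_S^2}.
\]
If $v$ is a Jacobi field and $\zeta$ is as in \eqref{eq:cut}, then
$Q(\zeta v)=\int_N|\nabla\zeta|^2v^2$ tends to $0$ as $\zeta\to1$, so $v=0$.
This proves (b).

Next let $k:=r^{1/2}+Br^{3/2}$. Since $|H_2|\leq Cr^{-3}$ on $N$,
\eqref{eq:roots} shows that, for a large constant $B$,
\begin{equation}\label{eq:force}
\cL(k\psi)+H_2\geq r^{-3}
\end{equation}
on $N$ near $S$. Adding to $H_2$ a large nonnegative function with compact
support, we make \eqref{eq:force} true on all of $N$. This does not affect
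$\cL$ or $\psi$. The metric is now fixed. It satisfies (a) and (b), and it does
not depend on $W$.

\begin{lemma}\label{le:fam}
There are $\mu\geq1$ and $\sigma_0,c>0$ such that, for $\delta>0$ and
$\mu\delta^{7/6}\leq\sigma\leq\sigma_0$, the sets $\{f+\delta k=\sigma\}$ are
smooth closed hypersurfaces with bounded geometry at scale $r$, on which
\[
r\geq c\,\delta^{1/3},\qquad H_0+\delta H_2\geq\delta r^{-3}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal R:=\{-\sigma_0r^{7/2}\leq f\leq\sigma_0\}$. If $\sigma_0$ is
small, then $|\nabla f|\geq cr^{5/2}$ and $a\geq cr^{-9/2}$ in $\mathcal R$.
This follows from \eqref{eq:f0} and homogeneity near $S$, and from continuity
elsewhere. The gradient of $\mathcal Tk+H_2[f]-r^{-3}$ is $O(r^{-5})$ in
$\mathcal R$. So \eqref{eq:T} and \eqref{eq:force} give
\[
\mathcal Tk+H_2[f]\geq r^{-3}-C|f|r^{-15/2}\qquad\text{in }\mathcal R .
\]

Put $\Phi:=f+\delta k$. On $\{\Phi=\sigma\}$ we have
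$\sigma\leq Cr^{7/2}+C\sigma^{6/7}r^{1/2}$. Hence $r\geq c\sigma^{2/7}$, with
$c$ independent of $\mu$, and
\begin{equation}\label{eq:small}
\delta r^{-3}+\delta^2\sigma^{-1}r^{-5/2}\leq C\mu^{-6/7}.
\end{equation}
For large $\mu$, the level set therefore lies in $\mathcal R$. Near it we have
$|\nabla\Phi|\geq cr^{5/2}$ and $|\nabla^j\Phi|\leq C_jr^{7/2-j}$, which gives
bounded geometry. By Taylor's formula at scale $r$, and because
$|f|\leq\sigma+C\delta r^{1/2}$,
\begin{align*}
H_0[\Phi]+\delta H_2[\Phi]&=a\sigma+\delta(\mathcal Tk+H_2[f])
+O(\delta^2r^{-7})\\
&\geq\delta r^{-3}+\sigma r^{-9/2}\big(c-C\delta r^{-3}
-C\delta^2\sigma^{-1}r^{-5/2}\big).
\end{align*}
We conclude by \eqref{eq:small}, taking $\mu$ large.
\end{proof}

\subsection{Subsolutions}

Let $u_\star$ be the increasing solution of $u''=\frac12W'(u)$ which joins $-1$
to $1$, and let $w_\star:=u_\star'$. We translate it so that
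$\int\tau w_\star^2\,d\tau=0$, and we put
\[
\kappa:=\frac{\int\tau^2w_\star^2\,d\tau}{2\int w_\star^2\,d\tau}>0 .
\]

\begin{lemma}\label{le:sub}
Consider a family of hypersurfaces $\Gamma$ with bounded geometry at scale
$\rho$, such that $c\e^{2/3}\leq\rho\leq C$ and
$\mathfrak m:=H_0+\kappa\e^2H_2\geq c\e^2\rho^{-3}$. Let $t$ be the signed
distance to $\Gamma$. For small $\e$ there is a smooth function $\underline u$
such that
\[
\e^2\Delta\underline u-\tfrac12W'(\underline u)>0,\qquad
|\underline u+\e^4|\leq1,
\]
and $\underline u=\pm1-\e^4$ where $\pm t\geq2\e\log^2\e$. The construction is
local and depends continuously on $\Gamma$.
\end{lemma}

\begin{proof}
Let $L_0:=\del_\tau^2-\frac12W''(u_\star)$. The right hand sides of
\[
L_0\psi_1=-\tau w_\star,\qquad L_0\psi_2=(\kappa-\tfrac12\tau^2)w_\star
\]
are orthogonal to $w_\star$. So variation of constants yields solutions which
are bounded, with their first two derivatives, by a polynomial times $w_\star$.
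With $\tau=t/\e$, put
\[
\tilde u:=u_\star(\tau)+\e^2H_1\psi_1(\tau)+\e^3H_2\psi_2(\tau).
\]
We have $|\nabla^iH_j|\leq C\rho^{-1-i-j}$, and the remainder in the expansion
of $\Delta t$ is $O(|t|^3\rho^{-4})$. Hence, for $|\tau|\leq2\log^2\e$,
\[
\e^2\Delta\tilde u-\tfrac12W'(\tilde u)=\Big(\e\,\mathfrak m
+O\big((\e^3\rho^{-2}|H_0|+\e^4\rho^{-4})|\log\e|^C\big)\Big)w_\star
\geq\tfrac12\e\,\mathfrak m\,w_\star .
\]
Here we used $|H_0|\leq C\mathfrak m$ and $\e/\rho\leq C\e^{1/3}$. In this
range $|\tilde u|<1$, because $w_\star\leq C(1-|u_\star|)$.

We interpolate between $\tilde u$ and $\pm1$ where
$\log^2\e\leq\pm\tau\leq2\log^2\e$. The resulting error is smaller than any
power of $\e$. Finally we subtract $\e^4$, which adds
$(\frac12W''(u_\star)+o(1))\e^4$ to the left hand side. This term is at least
$c\e^4$ when $|\tau|$ exceeds a fixed constant. For the other values of $\tau$
it is absorbed by $\e\,\mathfrak m\,w_\star\geq c\e^3$.
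\end{proof}

A solution of the Allen-Cahn equation cannot be touched from below by
$\underline u$ at an interior point. So a strict inequality $u>\underline u$
persists when $\Gamma$ moves continuously, as long as it holds on the boundary
of the domain.

\subsection{A Liouville property}

We say that a closed set $\Omega\subset\R^8$ satisfies $(*)$ if
$H_0[\varphi](x)\leq0$ whenever $\varphi$ is smooth near $x\in\Omega$,
$\nabla\varphi(x)\neq0$, and $\varphi|_\Omega$ has a local maximum at $x$. It
is enough to test strict maxima, as one sees by subtracting $|\cdot-x|^4$.
Hence $(*)$ is preserved by local Hausdorff limits, as well as by dilations.

In the next lemma, $f$ is the homogeneous function on $\R^8$ given by one of
the poles, and $\Sigma$ is the link of $\bC_0$. This is where the choice of the
cone matters.

\begin{lemma}\label{le:liou}
If $\Omega$ satisfies $(*)$, $\Omega\cap\{f>0\}$ is bounded and
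$\Omega\cap\Sigma=\emptyset$, then $\Omega$ is empty.
\end{lemma}

\begin{proof}
{\bf Step 1.} By \eqref{eq:f0}, $f$ cannot have a positive maximum on $\Omega$.
So $f\leq0$ on $\Omega$. For small $\lambda>0$, the function
$\varphi:=f+\lambda r^{7/2}$ is negative on $\Omega\cap\del B_1$. Suppose that
it has a positive maximum on $\Omega\cap\overline B_1$. At the maximum point we
have $0<r<1$ and $|f|\leq\lambda r^{7/2}$. By \eqref{eq:T} and
\eqref{eq:roots}, $\mathcal Tr^{7/2}=c/r$ on $\bC_0$, with $c>0$. Therefore
\[
H_0[\varphi]=a\varphi+c\lambda/r+O(\lambda^2/r)>0
\]
at this point, against $(*)$. Thus $\varphi\leq0$ on $\Omega\cap B_1$, and so
$p\leq b_1q$ there, for some $b_1<1/\sqrt5$.

\smallskip\noindent{\bf Step 2.} We show that $0\notin\Omega$. Testing with
spheres, we see that $\Omega$ has no isolated point. If $0\in\Omega$, let
$b\leq b_1$ be the upper limit of $p/q$ as $x\to0$ in $\Omega\setminus\{0\}$,
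and let $x_j$ realize it. A limit $\Omega'$ of the sets $|x_j|^{-1}\Omega$
satisfies $(*)$, lies in $\{p\leq bq\}$, and contains a unit vector at which
$p=bq$. If $b>0$, this contradicts $(*)$, because $H_0[p-bq]$ has the sign of
$1-5b^2$ at that point. If $b=0$, then $\Omega'\subset\{0\}\times\R^6$. The
distance to a parallel $6$-plane is constant on $\Omega'$ and has $H_0>0$,
which is again a contradiction.

\smallskip\noindent{\bf Step 3.} Let $k_1:=q^{-3/2}(q^2-p^2)$ and
$\varphi_s:=f_1-sk_1$. On the compact set $\{r=1,\ 5p^2\leq q^2\}$ we have
$\nabla f_1\neq0$. By \eqref{eq:f1}, $H_0[f_1]\geq0$ there, with equality only
on $\{p=0\}$ and on $\bC_0$. On both of these sets, the derivative of
$H_0[\varphi_s]$ at $s=0$ is positive. Indeed, on $\{p=0\}$,
\[
|\nabla\varphi_s|H_0[\varphi_s]=2\del_p^2\varphi_s+5q^{-1}\del_q\varphi_s
=\tfrac32s\,q^{-3/2}.
\]
On $\bC_0$, $H_0[f_1]$ vanishes to second order. As in \eqref{eq:T}, the
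derivative is $-\cL(k_1/|\nabla f_1|)$, a positive multiple of
$-\cL r^{-5/2}>0$.

Hence $H_0[\varphi_s]>0$ on this compact set for all $s\in(0,s_0]$, if $s_0$ is
small. By homogeneity, $H_0[\varphi_{s_0}]>0$ on $\{r\geq1,\ 5p^2\leq q^2\}$.
By Steps 1 and 2, a dilation of $\Omega$ lies in this region, where
$\varphi_{s_0}\leq-cr^{1/2}$. If $\Omega$ were not empty, $\varphi_{s_0}$ would
attain its maximum on this dilation, contradicting $(*)$.
\end{proof}

\subsection{The proof of Theorem \ref{th:4}}

It remains to prove (c). Assume that such a sequence exists, and denote it by
$u_\e$. Since $M^+$ is connected, we may assume that $u_\e\to1$ locally
uniformly in $M^+$, after extracting a subsequence and replacing $u_\e$ and
$W(u)$ by $-u_\e$ and $W(-u)$ if necessary.

Fix $\eta\in(0,1)$ such that $W''>0$ on $[1-\eta,1]$, and put
$\Omega_\e:=\{u_\e\leq1-\eta\}$. Off this set,
$\e^2\Delta(1-u_\e)\geq c(1-u_\e)$. By comparison,
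\begin{equation}\label{eq:exp}
1-u_\e\leq C\exp\big(-c\operatorname{dist}(\cdot,\Omega_\e)/\e\big).
\end{equation}

\smallskip\noindent{\bf Step 1.} Let $\delta:=\kappa\e^2$.
Lemma~\ref{le:sub}, with $\rho=r$, applies to the hypersurfaces of
Lemma~\ref{le:fam} and gives subsolutions $\underline u_\sigma$ on $M$. Outside
the compact set $\{f\geq\sigma_0/2\}\subset M^+$ we have
$\underline u_{\sigma_0}=-1-\e^4$. Together with \eqref{eq:exp}, this shows
that $u_\e>\underline u_{\sigma_0}$ for small $\e$. We let $\sigma$ decrease to
$\mu\delta^{7/6}$ and conclude that
\begin{equation}\label{eq:incl}
\Omega_\e\ \text{ lies within distance $2\e\log^2\e$ of }\
\{f+\delta k\leq\mu\delta^{7/6}\}.
\end{equation}

\smallskip\noindent{\bf Step 2.} We work in the flat neighborhood of one pole.
Let $l_\e\to0$ be such that $\delta l_\e^{-3}\to b\in[0,\infty)$. Then
$\e\log^2\e=o(l_\e)$. By \eqref{eq:incl}, every limit of the sets
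$l_\e^{-1}\Omega_\e$ is contained in
\begin{equation}\label{eq:lim}
\{f+b\,r^{1/2}\leq\mu b^{7/6}\}.
\end{equation}
Fix $b_0>0$ with $\mu b_0^{1/6}<1$. For $b=b_0$ the set \eqref{eq:lim} misses
$\Sigma$. So the continuous function
$l\mapsto\operatorname{dist}(\Sigma,l^{-1}\Omega_\e)$ exceeds a fixed $d_0>0$
at $l=(\delta/b_0)^{1/3}$. On the other hand, for each fixed small $l$ it tends
to $0$ with $\e$, because the nodal sets converge to $\overline N$. Let $l_\e$
be the first value of $l$ beyond $(\delta/b_0)^{1/3}$ at which it equals $d_0$.
Then $l_\e\to0$ and $\tilde\e:=\e/l_\e\to0$.

Along a subsequence, $l_\e^{-1}\Omega_\e$ converges to a closed set $\Omega$
with $\operatorname{dist}(\Sigma,\Omega)=d_0$. In particular $\Omega$ is
nonempty and misses $\Sigma$. By \eqref{eq:lim}, $\Omega\cap\{f>0\}$ is
bounded.

\smallskip\noindent{\bf Step 3.} We check that $\Omega$ satisfies $(*)$, by an
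argument which goes back to \cite{ESS}. If it does not, there are $\varphi$ and
a small closed ball $B$ centered at some $x\in\Omega$ such that $\varphi(x)=0$,
$\varphi<0$ on the rest of $\Omega\cap B$, and $\nabla\varphi\neq0$ and
$H_0[\varphi]>0$ on $2B$. Choose $s>0$ so small that $\varphi\leq-3s$ on
$\Omega\cap\del B$.

The rescaled functions $\tilde u$ solve the equation with parameter $\tilde\e$.
By \eqref{eq:exp}, $\tilde u>1-\tilde\e^4$ on any given compact set which
misses $\Omega$, when $\e$ is small. Apply Lemma~\ref{le:sub}, with $\tilde\e$
and $\rho=1$, to the hypersurfaces $\{\varphi=\sigma\}$, $|\sigma|\leq s$. The
resulting subsolutions satisfy $\tilde u>\underline u_\sigma$ on $\del B$.
Indeed, $\tilde u>1-\tilde\e^4$ on the part where $\varphi\geq-2s$, and
$\underline u_\sigma<-1$ on the rest. In the same way, distinguishing
$\varphi\geq s/2$ from $\varphi<s/2$, we get $\tilde u>\underline u_s$ on $B$.
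Letting $\sigma$ decrease, we obtain
$\tilde u>\underline u_{-s}=1-\tilde\e^4$ in a fixed neighborhood of $x$. This
is impossible, since $x\in\Omega$.

Thus $\Omega$ is a nonempty set which satisfies the assumptions of
Lemma~\ref{le:liou}. This contradiction completes the proof. \qed

\end{document}
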